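# Homotopy links and the Banach–Mazur compacta

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Banach–Mazur compactum $\mathrm{BM}(n)$ is the space of isometry classes of $n$-dimensional real normed spaces. An old problem asks whether it is homeomorphic to the Hilbert cube, and the answer is known to be negative for $n=2$. We prove that the answer is positive for every $n\ge 3$, and for every $n\geq 2$ over the complex numbers and the quaternions. The only obstruction is the homotopy link of the Euclidean point, which we compute through a neighborhood model. The same method answers a question of West on hyperspaces. If a compact Lie group $G$ acts on a non-degenerate Peano continuum $X$, then $2^X/G$ is a Hilbert cube if and only if a maximal torus of $G$ does not act transitively.

---

Banach and Mazur measured the distance between two $n$-dimensional normed spaces $E$ and $F$ by
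$$\log \inf\{\|a\|\,\|a^{-1}\| \mid a\colon E\to F \text{ a linear isomorphism}\}.$$
This turns the set of isometry classes into a compact metric space $\mathrm{BM}(n)$. Two questions about its topology, usually attributed to Pełczyński, are recorded in [Wes90, Problem 899]. Is $\mathrm{BM}(n)$ an absolute retract? Is it homeomorphic to the Hilbert cube $Q=[0,1]^{\mathbb N}$?

The first question has a positive answer [ABF98, Ant00]. The second has a negative answer for $n=2$, because removing the Euclidean plane from $\mathrm{BM}(2)$ leaves a non-contractible space [AB98, Ant00]. For every $n\geq 2$, the complement of the Euclidean point is a Hilbert cube manifold [Ant03, ABR04]. Moreover, $\mathrm{BM}(n)$ is the orbit space of an $O(n)$-action on a compact space of convex bodies, and Antonyan showed that one obtains a Hilbert cube if $O(n)$ is replaced by a subgroup that is not transitive on the unit sphere [Ant03]. To our knowledge, the second question itself has not been decided for any $n\ge3$.

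What remains is thus a question about how one singular point is attached to the rest of the space. In stratified homotopy theory this is recorded by Quinn's *homotopy link* [Qui88], the space of paths that start in a stratum and leave it at once. In [Waa24], Waas computes the homotopy links of stratified cell complexes. He models them by neighborhoods carrying almost stratum-preserving retractions, and builds the required families of exit paths one cell at a time. We use similar constructions for orbit spaces of infinite-dimensional $G$-spaces and combine them with Oliver's transfer. Write $\mathrm{BM}_{\mathbb K}(n)$ for the Banach–Mazur compactum over $\mathbb K$.

**Main Result A** (Theorem 3.1.4). *Let $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$ and $n\ge 2$. Then $\mathrm{BM}_{\mathbb K}(n)$ is homeomorphic to the Hilbert cube if and only if $(\mathbb K,n)\neq(\mathbb R,2)$.*

In particular, the spaces $\mathrm{BM}(n)$ with $n\geq 3$ are homogeneous and all homeomorphic to each other.

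There is a parallel problem for the hyperspace $2^X$ of non-empty closed subsets of a compact metric space $X$. West asked whether $2^G/G$ is an absolute retract, and whether it is a Hilbert cube, when a compact connected Lie group $G$ acts on itself by translation (see [Wes90] and the introduction of [Ant03]). Toruńczyk and West showed that it is not a Hilbert cube for the circle [TW80]. Antonyan proved that it is always an absolute retract, and that $2^X/G$ is a Hilbert cube when $G$ is finite and $X$ is a non-degenerate Peano continuum [Ant03]. We answer the remaining question for all actions on such continua.

**Main Result B** (Theorem 3.2.3). *Let a compact Lie group $G$ act on a non-degenerate Peano continuum $X$. Then $2^X/G$ is homeomorphic to the Hilbert cube if and only if a maximal torus of $G$ does not act transitively on $X$. In particular, for $G$ connected, $2^G/G$ is a Hilbert cube if and only if $G$ is non-abelian.*

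### 0.1 Overview of the article

In the essential cases, both results concern an orbit space $Y/G$, where $Y$ is a compact equivariant absolute retract with a single fixed point $*$. By Toruńczyk's characterization of $Q$, we need two self-maps of $Y/G$ that are close to the identity and have disjoint images. They cannot both be induced by equivariant maps, since those fix $*$. The point has to be moved after passing to orbits. We proceed as follows.

1. In Section 1.2 we model the homotopy link of $*$ by the punctured space, and show that the identity can be pushed off $*$ if this link is contractible.
2. In Section 1.3 we isolate the properties shared by norms and hyperspaces, and state a recognition theorem for their orbit spaces (Theorem 1.3.3).
3. In Section 2.1 we construct equivariant exit homotopies cell by cell. This provides general position away from $*$.
4. In Section 2.2 we show that the link is contractible as soon as the normalizer of a maximal torus fixes a second point of $Y$. For $n\ge3$, the normalizer of a maximal torus of $O(n)$ preserves a non-Euclidean norm. For $n=2$ it is all of $O(2)$.
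5. In Section 2.3 we show that the link has non-trivial homology in the remaining cases. The recognition theorem follows in Section 2.4.
6. In Section 3 we verify its hypotheses for norms and for hyperspaces.

The theorems of [Waa24] concern stratified cell complexes and are not applied here. We give the constructions that we need.

## 1 Basic notions: From homotopy links to Hilbert cubes

We first fix notation and list the results quoted from the theory of retracts. We then explain how the homotopy link of a point enters the recognition of the Hilbert cube.

### 1.1 Language and notation

**Notation 1.1.1.** We write $I=[0,1]$. Maps are continuous and subgroups are closed.

- $G$ is a compact Lie group, $G_0$ its identity component, $T\subset G_0$ a maximal torus, and $N$ the normalizer of $T$ in $G$.
- Metrizable $G$-spaces carry an invariant metric, and their orbit spaces carry the quotient metric. Thus $\varepsilon$-close $G$-maps induce $\varepsilon$-close maps of orbit spaces.
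- Representations are finite-dimensional and, unless stated otherwise, unitary. The unit sphere of $V$ is $S(V)$.
- A metrizable $G$-space $E$ is a *$G$-AR* if every $G$-map into $E$ from a closed invariant subset of a metrizable $G$-space extends equivariantly to the whole space. It is a *$G$-ANR* if such maps extend to an invariant neighborhood.

Equivariant retracts of $G$-ARs are $G$-ARs, and invariant open subsets of $G$-ARs are $G$-ANRs. Applying $G\times_H-$ to an extension problem shows that a $G$-ANR is an $H$-ANR for every subgroup $H$.

**Recollection 1.1.2.** We use the following results on compact Lie group actions.

1. The orbit space of a compact $G$-AR is an AR [Ant90].
2. A $G$-ANR has the $G$-homotopy type of a $G$-CW complex [Mur83]. By the equivariant Whitehead theorem, it is therefore $G$-contractible if the fixed sets of all subgroups are contractible.
3. A compact smooth $G$-manifold, possibly with boundary, admits a finite $G$-CW structure [Ill83].
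4. The $G$-maps from a compact metrizable $G$-space to representations separate points, by the Peter–Weyl theorem. Countably many of them suffice, since the complement of the diagonal is Lindelöf.

**Recollection 1.1.3.** We use the following results on the Hilbert cube.

1. A compact AR is homeomorphic to $Q$ if, for every $\varepsilon>0$, it has two self-maps that are $\varepsilon$-close to the identity and have disjoint images [Tor80].
2. $Q$ is homogeneous [Kel31]. The complement of a vertex is convex, so the complement of every point of $Q$ is contractible.

### 1.2 The homotopy link of a point

In this subsection $(Y,*)$ is a pointed compact metric space. We write $Y^\circ=Y\setminus\{*\}$, and regard $Y$ as stratified by $\{*\}$ and $Y^\circ$.

**Definition 1.2.1.** The *homotopy link* $\operatorname{HoLink}(Y,*)$ is the space of paths $\gamma\colon I\to Y$ with $\gamma^{-1}(*)=\{0\}$, in the topology of uniform convergence.

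**Definition 1.2.2.** An *almost stratum-preserving contraction* of $(Y,*)$ is a map $R\colon Y\times I\to Y$ such that $R_1=\mathrm{id}$ and
$$R^{-1}(*)=(Y\times\{0\})\cup(\{*\}\times I).$$

The next statement goes back to [Qui88]. Its proof is the two-strata case of the operation $\star$ in [Waa24].

**Proposition 1.2.3.** *If $(Y,*)$ has an almost stratum-preserving contraction $R$, then evaluation at $1$ is a homotopy equivalence $\operatorname{HoLink}(Y,*)\to Y^\circ$.*

*Proof.* The map $\iota(y)=R(y,-)$ is a section of the evaluation. For $\gamma$ in the homotopy link and $s\in I$, put
$$(\gamma\star_s R)(t)=\begin{cases}R(\gamma(s),t/s)& t<s,\\ \gamma(t)& t\ge s.\end{cases}$$
This path again lies in the homotopy link. Joint continuity in $(\gamma,s,t)$ is clear except where $s=t=0$. There it follows from the uniform continuity of $R$ and from $R(\{*\}\times I)=\{*\}$. Since $\gamma\star_0R=\gamma$ and $\gamma\star_1R=\iota(\gamma(1))$, the section $\iota$ is a homotopy inverse. ∎

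**Proposition 1.2.4.** *Suppose that $(Y,*)$ has an almost stratum-preserving contraction $R$ and that $\operatorname{HoLink}(Y,*)$ is contractible. Then the identity of $Y$ is a uniform limit of maps $Y\to Y^\circ$.*

*Proof.* By Proposition 1.2.3 there is a homotopy $c\colon Y^\circ\times I\to Y^\circ$ from $c_0=\mathrm{id}$ to a constant map with value $y_0$. Let $U$ be the open $\varepsilon$-ball around $*$. By compactness, we can choose $\tau\in(0,1)$ with $R_\tau(Y)\subset U$, and $\delta>0$ such that $R(\{y\}\times I)\subset U$ whenever $d(y,*)\le3\delta$. Writing $s=d(y,*)/\delta$, define
$$w(y)=\begin{cases}R_\tau(y_0)& s\le 1,\\ R_\tau(c(y,2-s))&1\le s\le2,\\ R\big(y,\tau+(1-\tau)(s-2)\big)&2\le s\le 3,\\ y& s\ge3.\end{cases}$$
The formulas agree on overlaps. In each of them $R$ is evaluated at a point of $Y^\circ$ and a positive time, so $w$ takes values in $Y^\circ$. If $s\le3$, then both $y$ and $w(y)$ lie in $U$. Hence $w$ is $2\varepsilon$-close to the identity. ∎

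### 1.3 Admissible pairs

To make two maps disjoint, we will move one into an invariant subset $Z$ and the other out of it. Separation by an invariant property is also the approach of [Ant03].

**Definition 1.3.1.** Let $Z\subset E$ be a subset and $f\colon P\to E$ a map. An *exit homotopy* of $f$ from $Z$ is a map $\Phi\colon P\times I\to E$ with $\Phi_0=f$ and $\Phi_t(P)\cap Z=\emptyset$ for all $t>0$.

**Definition 1.3.2.** An *admissible pair* $(Y,Z)$ consists of a compact $G$-AR $Y$ and an invariant subset $Z\subset Y$, not necessarily closed, with the following properties.

- **(A1)** The identity of $Y$ is a uniform limit of $G$-maps $Y\to Z$.
- **(A2)** For every subgroup $H$ such that $Y^H$ has more than one point, the identity of $Y^H$ has an exit homotopy from $Z^H$.

No equivariance is required in (A2). Note that $Y^G$ is non-empty because $Y$ is a $G$-AR. If $Y^G=\{*\}$, then $*\in Z$ by (A1).

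**Theorem 1.3.3.** *Let $(Y,Z)$ be an admissible pair.*

*(a) If $Y^G$ has more than one point, then $Y/G\cong Q$.*

*Suppose instead that $Y^G=\{*\}$, and that $(Y,*)$ has a $G$-equivariant almost stratum-preserving contraction.*

*(b) If $Y^N\ne\{*\}$, then $\operatorname{HoLink}(Y/G,*)$ is contractible and $Y/G\cong Q$.*

*(c) If $G_0=T\neq 1$, and $Y^H=\{*\}$ holds exactly for the subgroups $H\supset T$, then $\operatorname{HoLink}(Y/G,*)$ has non-zero reduced real homology and $Y/G\not\cong Q$.*

The proof is given in Section 2.4, once the links have been computed.

## 2 Homotopy links in orbit spaces

In this section we replace $G$-ANRs by equivariant cell complexes. We use them first to construct exit homotopies, and then to study the model $Y^\circ/G$ of the homotopy link.

### 2.1 Exit homotopies, cell by cell

**Proposition 2.1.1.** *Let $E$ be a $G$-ANR and $Z\subset E$ an invariant subset. Suppose that for every subgroup $H$ the identity of $E^H$ has an exit homotopy $h^H$ from $Z^H$.*

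1. *Every $G$-map from a finite $G$-CW complex to $E$ has an equivariant exit homotopy from $Z$.*
2. *For every compact invariant $C\subset E$, the inclusion of $C$ is a uniform limit of $G$-maps $C\to E\setminus Z$.*

*Proof.* (1) By induction it suffices to extend an equivariant exit homotopy over one cell $G/H\times D^k$. Put $L=(D^k\times\{0\})\cup(S^{k-1}\times I)$. The given data amount to a map $\psi\colon L\to E^H$ that sends $S^{k-1}\times(0,1]$ outside $Z$. Choose a retraction $\rho\colon D^k\times I\to L$ and set
$$\psi'(z)=h^H\big(\psi(\rho(z)),\ \min\{1,\operatorname{dist}(z,L)\}\big).$$
This extends $\psi$, and it sends every point outside $L$ to $E^H\setminus Z$. Since $Z$ is invariant, $(gH,z)\mapsto g\psi'(z)$ is the required extension.

(2) By Recollection 1.1.2(4), we can embed $C$ equivariantly in a countable product $\prod_i V_i$ of representations. The inclusion $C\to E$ extends to a $G$-map $\varphi\colon O\to E$ on an invariant open neighborhood $O$ of $C$ in this product.

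Let $\pi_m$ be the projection onto the subspace $V_{\le m}=V_1\oplus\dots\oplus V_m$. The maps $\pi_m$ converge uniformly to the identity. Given $\varepsilon>0$, compactness of $C$ therefore provides an $m$ such that $\pi_m(C)\subset O$ and $\varphi\pi_m|_C$ is $\varepsilon$-close to the inclusion.

Choose a smooth invariant function on $V_{\le m}$ that equals $1$ on $\pi_m(C)$ and has compact support in $O\cap V_{\le m}$. Its superlevel set $P$ at a regular value in $(0,1)$ is a compact smooth $G$-manifold with $\pi_m(C)\subset P\subset O$. By Recollection 1.1.2(3) and part (1), $\varphi|_P$ has an equivariant exit homotopy $\Phi$. For small $t>0$, the map $\Phi_t\pi_m|_C$ misses $Z$ and is $2\varepsilon$-close to the inclusion. ∎

### 2.2 Contractible links

The following theorem arose from Oliver's proof of the Conner conjecture [Oli76].

**Recollection 2.2.1** (The Oliver transfer; [LMM81], see also [May96]). Let $E$ be a $G$-CW complex, $H\subset G$ a subgroup, $A$ an abelian group and $\pi\colon E/H\to E/G$ the projection. For every $i\geq 0$ there is a homomorphism
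$$\operatorname{tr}\colon H^i(E/H;A)\to H^i(E/G;A)$$
such that $\operatorname{tr}\circ\pi^*$ is multiplication by the Euler characteristic $\chi(G/H)$.

No finiteness assumption on $E$ is needed. As in the deduction of the Conner conjecture, we apply the transfer to $H=N$.

**Proposition 2.2.2.** *Let $E$ be a $G$-ANR such that $E^H$ is contractible for every subgroup $H\subset N$. Then $E/G$ is contractible.*

*Proof.* By Recollection 1.1.2(2), applied to $N$, the space $E$ is $N$-contractible. In particular, $E$ and $E/N$ are contractible.

All maximal tori are conjugate under $G_0$, so $G=G_0N$. Hence $G/N=G_0/(N\cap G_0)$ is connected, and $\chi(G/N)=1$ by the theorem of Hopf and Samelson.

We first show that the path-connected space $E/G$ is simply connected. Choose $x\in E^N$. Its orbit is a quotient of $G/N$ and so is path-connected. Paths lift along $E\to E/G$ [Bre72, Theorem II.6.2]. A loop at $[x]$ thus lifts to a path from $x$ to a point of $Gx$, which we can close up by a path inside $Gx$. This shows that $\pi_1(E,x)\to\pi_1(E/G,[x])$ is onto. Its source is trivial.

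Now replace $E$ by a $G$-homotopy equivalent $G$-CW complex. This changes neither $E/N$ nor $E/G$ up to homotopy, and $E/G$ becomes a CW complex. By Recollection 2.2.1, $H^i(E/G;A)$ injects into $H^i(E/N;A)$, which vanishes for $i>0$. Taking $A=\mathbb Q/\mathbb Z$ gives $H_i(E/G;\mathbb Z)=0$ for $i>0$. A simply connected acyclic CW complex is contractible. ∎

### 2.3 Non-contractible links

For the negative result we compare the link with quotients of representation spheres. The following lemma is proved in Appendix A.

**Lemma 2.3.1.** *Suppose that $G_0=T\ne1$. There are a $G$-representation $V\neq 0$ with $V^T=0$ and a class $z\in\widetilde H_*(S(V)/G;\mathbb R)$ whose image in $\widetilde H_*(S(V\oplus V')/G;\mathbb R)$ is non-zero for every $G$-representation $V'$ with $(V')^T=0$.*

**Proposition 2.3.2.** *Suppose that $G_0=T\ne1$. Let $E$ be a metrizable $G$-space such that $E^T=\emptyset$ and $E^H$ is contractible whenever $H\not\supset T$. Then $\widetilde H_*(E/G;\mathbb R)\neq0$.*

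*Proof.* Take $V$ and $z$ from Lemma 2.3.1. The sphere $S(V)$ is a finite $G$-CW complex, and none of its isotropy groups contains $T$. Induction over its cells therefore gives a $G$-map $f\colon S(V)\to E$.

Suppose that $z$ maps to zero in $\widetilde H_*(E/G;\mathbb R)$. Singular chains have compact support and the orbit map is proper. Hence $z$ already maps to zero in $\widetilde H_*(C/G;\mathbb R)$, for some compact invariant $C\subset E$ containing the image of $f$.

Every $y\in C$ is moved by an element of $T$. By Recollection 1.1.2(4), some $G$-map from $C$ to a representation sends $y$ to a vector that is not fixed by $T$. Since $T$ is normal, projection onto the orthogonal complement of the $T$-fixed subspace is $G$-equivariant, and the resulting map is non-zero near $y$. Taking the direct sum of finitely many such maps and normalizing, we obtain a $G$-map $f'\colon C\to S(V')$ with $(V')^T=0$.

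The $G$-homotopy
$$(x,\theta)\mapsto\big(\cos\theta\cdot x,\ \sin\theta\cdot f'f(x)\big),\qquad 0\le\theta\le\pi/2,$$
connects the inclusion $S(V)\to S(V\oplus V')$ to a map that factors through $C$. So the inclusion kills $z$, contrary to Lemma 2.3.1. ∎

### 2.4 The proof of Theorem 1.3.3

*Proof.* The space $Y/G$ is a compact AR by Recollection 1.1.2(1). We write $\bar f$ for the map of orbit spaces induced by a $G$-map $f$.

(a) Every $Y^H$ contains $Y^G$, so (A2) applies to all subgroups. Proposition 2.1.1, with $C=E=Y$, gives $G$-maps $v\colon Y\to Y\setminus Z$ arbitrarily close to the identity. By (A1) there are $G$-maps $u\colon Y\to Z$ arbitrarily close to the identity. Since $Z$ is invariant, $\bar u$ and $\bar v$ have disjoint images, and Recollection 1.1.3(1) applies.

For (b) and (c), let $R$ be the equivariant contraction. It descends to an almost stratum-preserving contraction of $(Y/G,*)$, so Proposition 1.2.3 gives
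$$\operatorname{HoLink}(Y/G,*)\simeq Y^\circ/G. \tag{1}$$
Suppose that $Y^H\neq\{*\}$, and let $h$ be the exit homotopy from (A2). Since $*\in Z$, it restricts to a homotopy of $(Y^\circ)^H$, and $h_1$ is a homotopy inverse of the inclusion $(Y^\circ)^H\to Y^H$. Moreover, $R$ contracts $Y^H$. Thus
$$(Y^\circ)^H\text{ is contractible whenever it is non-empty.}\tag{2}$$

(b) The fixed set $(Y^\circ)^H$ is non-empty for every $H\subset N$. By (2) and Proposition 2.2.2, $Y^\circ/G$ is contractible. By (1), so is the homotopy link.

Let $\varepsilon>0$. Proposition 1.2.4 gives a map $w\colon Y/G\to Y^\circ/G$ that is $\varepsilon$-close to the identity. Let $C\subset Y^\circ$ be the preimage of its image, a compact invariant set. The restricted exit homotopies above show that Proposition 2.1.1 applies to $E=Y^\circ$ and $Z\cap Y^\circ$. We obtain a $G$-map $v\colon C\to Y\setminus Z$ that is $\varepsilon$-close to the inclusion. Let $u\colon Y\to Z$ be a $G$-map that is $\varepsilon$-close to the identity.

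The self-maps $\bar u$ and $\bar v\circ w$ of $Y/G$ are $2\varepsilon$-close to the identity and have disjoint images. Hence $Y/G\cong Q$.

(c) By (2) and Proposition 2.3.2, $Y^\circ/G$ has non-zero reduced real homology. By (1), so does the homotopy link. Since $Y^\circ/G$ is the complement of a point in $Y/G$, Recollection 1.1.3(2) shows that $Y/G\not\cong Q$. ∎

## 3 Admissible pairs of norms and of closed subsets

It remains to present the spaces in Main Results A and B as orbit spaces of admissible pairs.

### 3.1 The Banach–Mazur compacta

**Notation 3.1.1.** Fix $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$ and $n\geq2$, and let $d=\dim_{\mathbb R}\mathbb K^n$. Scalars act on the right.

- A *norm* is a real norm $p$ on $\mathbb K^n$ with $p(x\lambda)=p(x)|\lambda|$ for $\lambda\in\mathbb K$. Its unit ball is $B_p$.
- The Euclidean norm is $e$, with unit ball $B$ and unit sphere $S$. The set $\mathcal N$ of norms is topologized by uniform convergence on $S$.
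- $G$ is the group $O(n)$, $U(n)$ or $Sp(n)$ of $\mathbb K$-linear isometries of $e$. It acts on $\mathcal N$ by $gp=p\circ g^{-1}$.
- $\mathrm{BM}_{\mathbb K}(n)$ is the set of norms modulo $\mathbb K$-linear isometry, with the Banach–Mazur distance defined by $\mathbb K$-linear isomorphisms.
- A norm is *smooth* if it is differentiable away from $0$. Equivalently, its unit ball has a unique real supporting hyperplane at each boundary point.

We use the standard description of the compactum by John position (compare [Ant00]).

**Construction 3.1.2.** By John's theorem [Joh48], $B_p$ contains a unique ellipsoid of maximal volume. It is centered at $0$, and its dilate by $\sqrt d$ contains $B_p$. Write it as $a_p(B)$, where $a_p$ is a positive definite symmetric real operator.

By uniqueness, $a_p$ commutes with multiplication by unit scalars and is therefore $\mathbb K$-linear. Uniqueness also gives $a_{gp}=ga_pg^{-1}$ for $g\in G$. Finally, $a_p$ depends continuously on $p$. Indeed, if $p_i\to p$, then the maximal volumes converge, so every limit point of the bounded sequence $a_{p_i}$ defines an ellipsoid of maximal volume in $B_p$.

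It follows that
$$r\colon\mathcal N\to J:=\{p\in\mathcal N\mid a_p=\mathrm{id}\},\qquad r(p)=p\circ a_p,$$
is an equivariant retraction, and that $r(p)$ is isometric to $p$.

The space $J$ lies in $\{p\in\mathcal N\mid d^{-1/2}e\le p\le e\}$. This is a convex invariant subset of the Banach space $C(S)$, and it is compact by the Arzelà–Ascoli theorem. It is a $G$-AR, since one can extend maps by Dugundji's theorem and then average over $G$. Hence its retract $J$ is a compact $G$-AR.

A $\mathbb K$-linear isometry between two norms in $J$ preserves $B$, so it lies in $G$. The continuous map $J/G\to\mathrm{BM}_{\mathbb K}(n)$ is therefore bijective, and by compactness
$$J/G\cong\mathrm{BM}_{\mathbb K}(n).$$

**Proposition 3.1.3.** *Let $Z\subset J$ be the set of smooth norms. Then $(J,Z)$ is an admissible pair, $J^G=\{e\}$, and $(J,e)$ has an equivariant almost stratum-preserving contraction.*

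*Proof.* The only norm in $J$ that is constant on $S$ is $e$. Since $G$ is transitive on $S$, we get $J^G=\{e\}$. The definition of $J$ also gives, for $p'\in\mathcal N$,
$$p\in J\ \text{ and }\ B\subset B_{p'}\subset B_p\quad\Longrightarrow\quad p'\in J.\tag{3}$$

*The contraction.* Put $R(p,t)=(1-t)e+tp$. This norm lies between $p$ and $e$, so it belongs to $J$ by (3). The map $R$ is equivariant, $R_1=\mathrm{id}$, and $R(p,t)=e$ holds exactly when $t=0$ or $p=e$.

*Property (A1).* For $0<\varepsilon<1$, let $u_\varepsilon(p)$ be the norm with unit ball $(1-\varepsilon)B_p+\varepsilon B$. By (3), this defines a $G$-map $u_\varepsilon\colon J\to J$. Every boundary point of the new unit ball lies on a Euclidean ball of radius $\varepsilon$ contained in it. The supporting hyperplane there is thus unique, and $u_\varepsilon(p)\in Z$. Since $p\le u_\varepsilon(p)\le(1-\varepsilon)^{-1}p$, the maps $u_\varepsilon$ converge uniformly to the identity.

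*Property (A2).* Suppose that $p\in J^H$ and $p\neq e$. We first construct an $H$-invariant norm that is not smooth. Choose a smooth path $\gamma$ in $S$ along which $p$ is not constant. The function $p\gamma$ is Lipschitz, so it has a non-zero derivative at some interior point $s_0$. Put $c=p(\gamma(s_0))$ and
$$q=\max(p,\,c\,e).$$
This is an $H$-invariant norm. The two one-sided derivatives of $q\gamma=\max(p\gamma,c)$ at $s_0$ are $0$ and $(p\gamma)'(s_0)$, in some order. So $q$ is not differentiable at $x=\gamma(s_0)$.

For a finite convex function $f$, the sum of one-sided directional derivatives $f'(x;y)+f'(x;-y)$ is non-negative and additive in $f$. It vanishes for all $y$ exactly when $f$ is differentiable at $x$. Hence $(1-t)p'+tq$ is not smooth, for any norm $p'$ and any $t\in(0,1]$. Smoothness is invariant under linear isomorphisms, so
$$h\colon J^H\times I\to J^H,\qquad h(p',t)=r\big((1-t)p'+tq\big),$$
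is an exit homotopy of the identity from $Z^H$. ∎

**Theorem 3.1.4.** *For $n\ge2$, the space $\mathrm{BM}_{\mathbb K}(n)$ is homeomorphic to $Q$ if and only if $(\mathbb K,n)\ne(\mathbb R,2)$.*

*Proof.* Let $T\subset G$ be the standard maximal torus, and let $\mathbb K^n=E_1\oplus\dots\oplus E_m$ be the isotypic decomposition of $\mathbb K^n$ as a real $T$-representation. For $\mathbb K=\mathbb R$, it consists of $\lfloor n/2\rfloor$ coordinate planes, together with a line if $n$ is odd. For $\mathbb K=\mathbb C$ or $\mathbb H$, it consists of the $n$ coordinate lines over $\mathbb K$.

The group $N$ permutes these summands isometrically. It therefore preserves the norm
$$q(x_1,\dots,x_m)=e(x_1)+\dots+e(x_m).$$
If $(\mathbb K,n)\neq(\mathbb R,2)$, then $m\ge2$ and $q$ is not smooth. So $r(q)\in J^N\setminus\{e\}$. By Proposition 3.1.3 and Theorem 1.3.3(b), $J/G\cong Q$.

The remaining case is the theorem of [AB98, Ant00], and it also follows from Theorem 1.3.3(c). Indeed, a subgroup of $O(2)$ containing $SO(2)$ fixes only $e\in J$. Any other subgroup is finite and preserves a centrally symmetric polygon. ∎

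**Corollary 3.1.5.** *For $n\geq 3$, the space of all convex bodies in $\mathbb R^n$, not necessarily symmetric, modulo affine transformations is homeomorphic to $Q$.*

*Proof.* This space is homeomorphic to $\mathrm{BM}(n)$ by [AJ13]. ∎

### 3.2 Hyperspaces of Peano continua

Let $X$ be a non-degenerate Peano continuum, that is, a compact, connected, locally connected metrizable space with more than one point. Let a compact Lie group $G$ act on $X$. We give $2^X$ the Hausdorff metric of an invariant metric on $X$.

**Recollection 3.2.1.** Let $P$ be a non-degenerate Peano continuum.

1. $2^P$ is an AR, and in fact a Hilbert cube [CS78].
2. There is a homotopy $h\colon2^P\times I\to2^P$ with $h_0=\mathrm{id}$ such that $h_t(A)$ is finite for all $A$ and all $t>0$ [CN85].
3. $P$ admits a compatible geodesic metric [Bin49]. For such a metric, the closed $s$-neighborhood $\nu_s(A)$ depends continuously on $(A,s)\in 2^P\times[0,\infty)$.

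**Proposition 3.2.2.** *Let $Z\subset 2^X$ consist of the sets with non-empty interior. Then $(2^X,Z)$ is an admissible pair. The fixed set $(2^X)^H$ is the single point $X$ exactly when $H$ acts transitively on $X$.*

*Proof.* For a map $f$ from a metrizable $G$-space to $2^X$, put
$$f^\sharp(y)=\bigcup_{g\in G}g^{-1}f(gy).$$
Since $G$ is compact, this set is compact and depends continuously on $y$. The map $f^\sharp$ is equivariant, and it agrees with $f$ on any invariant subset where $f$ is equivariant. Together with Recollection 3.2.1(1), this shows that $2^X$ is a $G$-AR, a result of [Ant03].

*Property (A1).* Choose a geodesic metric on $X$, not necessarily invariant. As $s\to0$, the maps $\nu_s$ converge uniformly to the identity of $2^X$. So do the $G$-maps $\nu_s^\sharp$, as one sees by measuring in the invariant metric. For $s>0$, the set $\nu_s^\sharp(A)$ contains $\nu_s(A)$ and hence lies in $Z$.

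*Property (A2).* The assignment $A\mapsto A/H$ is a homeomorphism $(2^X)^H\cong2^{X/H}$. This space is a point exactly when $H$ is transitive. Otherwise $X/H$ is a non-degenerate Peano continuum, and Recollection 3.2.1(2) gives a homotopy of the identity of $(2^X)^H$ whose values at positive times are finite unions of $H$-orbits.

An $H$-orbit with an interior point would be open and closed, and hence equal to $X$. So the orbits are nowhere dense, and so are their finite unions. The homotopy is therefore an exit homotopy from $Z^H$. ∎

**Theorem 3.2.3.** *The space $2^X/G$ is homeomorphic to $Q$ if and only if $T$ does not act transitively on $X$.*

*Proof.* If $G$ is not transitive, then neither is $T$, and $2^X/G\cong Q$ by Proposition 3.2.2 and Theorem 1.3.3(a).

Suppose that $G$ is transitive. Then $X$ is a closed connected manifold with an invariant Riemannian metric, and $*=X$ is the only fixed point of $2^X$. Using this metric, put $\ell(A)=\max_{x\in X}d(x,A)$ and
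$$R(A,t)=\nu_{(1-t)\ell(A)}(A).$$
Then $R$ is continuous and equivariant, and $R_1=\mathrm{id}$. We have $R(A,t)=X$ exactly when $(1-t)\ell(A)\ge \ell(A)$, that is, when $t=0$ or $A=X$. So $R$ is an almost stratum-preserving contraction.

Since $X$ is connected, a subgroup of finite index in a transitive subgroup is again transitive. If $T$ is not transitive, it follows that $N$ is not transitive. Then $(2^X)^N\neq\{*\}$, and $2^X/G\cong Q$ by Theorem 1.3.3(b).

Finally, suppose that $T$ is transitive. We may divide $G$ by the kernel of the action, since the image of $T$ is again a maximal torus. An effective transitive action of an abelian group is free. Hence $T$ and all its conjugates act freely. These conjugates cover $G_0$, so $G_0$ acts freely as well. It follows that $G_0=T$, and $T\ne1$ because $X$ is not a point.

A subgroup $H$ is transitive if and only if its identity component is transitive, which now means $H\supset T$. By Theorem 1.3.3(c), $2^X/G\not\cong Q$. ∎

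For the translation action of a non-trivial connected group $G$ on itself, $T$ is transitive exactly when $G=T$. For the trivial group, $2^G/G$ is a point. This gives the last assertion of Main Result B.

## A Orbit spaces of torus representations

Here we prove Lemma 2.3.1. Coefficients are real, and $H_c^*$ denotes cohomology with compact supports. We use repeatedly that the cohomology of a quotient by a finite group is the invariant part of the cohomology. The first lemma is a deletion–contraction argument of the kind used by Hughes and Swartz [HS12] to compute the homology of torus quotients of spheres.

**Lemma A.1.** *Let $T$ be a torus of dimension $k\geq 0$, and let $V$ be a $T$-representation with finite kernel.*

1. *$H^i_c(V/T)=0$ unless $i\equiv k \pmod 2$.*
2. *If $(V')^T=0$, then the restriction $H_c^*((V\oplus V')/T)\to H_c^*(V/T)$ is surjective.*

*Proof.* (1) We use induction on $\dim V$, for all tori at once. If $V=0$, then $k=0$ and the claim holds. Otherwise write $V=V_1\oplus L$, with $L$ a complex line. There are three cases.

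If $T$ acts trivially on $L$, then $V/T=V_1/T\times\mathbb R^2$, and the inductive hypothesis applies.

If $T$ has infinite kernel on $V_1$, then some circle in $T$ acts trivially on $V_1$ and non-trivially on $L$. In this case $V/T\cong V_1/T\times[0,\infty)$, which has no cohomology with compact supports.

In the remaining case, $T$ has finite kernel on $V_1$, and its kernel $K$ on $L$ has dimension $k-1$. The closed subspace $V_1/T\subset V/T$ has complement
$$\big(V_1\times(L\setminus0)\big)/T\cong V_1/K\times(0,\infty).$$
Apply the inductive hypothesis to the actions of $T$ and of the identity component $K_0$ on $V_1$. It shows that both the subspace and its complement have $H_c^*$ concentrated in degrees congruent to $k$. The long exact sequence gives the same for $V/T$.

(2) In the last case above, the connecting maps vanish for reasons of parity, so the restriction to the closed subspace is surjective. The claim follows by adding the summands of $V'$ one line at a time. ∎

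**Lemma A.2.** *Suppose that $G_0=T\neq1$. There is a $G$-representation $V$, faithful on $T$, with $V^T=0$ and $H_c^*(V/G)\neq0$.*

*Proof.* Let $k=\dim T$ and $W=G/T$. The finite group $W$ acts on the Lie algebra $\mathfrak t$ of $T$. Let $\omega\colon W\to\{\pm1\}$ be the determinant of this action.

We first find $j$ with $(\operatorname{Sym}^j\mathfrak t\otimes\omega)^W\neq0$. Let $\overline W$ be the image of $W$ in $GL(\mathfrak t)$, and choose a point of $\mathfrak t^*$ with trivial stabilizer in $\overline W$. Take a polynomial $f$ on $\mathfrak t^*$ that is $1$ at this point and $0$ on the rest of its orbit. Then $\sum_{w\in\overline W}\omega(w)\,wf$ is non-zero and transforms by $\omega$. The same holds for one of its homogeneous components, and we let $j$ be its degree.

Let $V_0$ be the orthogonal complement of the $T$-fixed subspace in a faithful $G$-representation. Put $V=V_0^{\oplus m}$, where $2m>k+2j+1$, and let $D=\dim_{\mathbb R}V$. The set $\Sigma\subset V$ of points with non-trivial stabilizer in $T$ is a finite union of subspaces $(V_0^t)^{\oplus m}$ with $1\neq t\in T$. Each has real codimension at least $2m$. Consequently $V\setminus\Sigma$ is $(2m-2)$-connected, and $H_c^i(\Sigma/T)=0$ for $i>D-2m$.

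The quotient $M=(V\setminus\Sigma)/T$ is a simply connected manifold of dimension $D-k$. The $W$-maps
$$M\xleftarrow{\ \simeq\ }(V\setminus\Sigma)\times_TEG\longrightarrow EG/T$$
identify $H_{2j}(M)$ with $H_{2j}(BT)\cong\operatorname{Sym}^j\mathfrak t$, because $2j\le 2m-2$. The group $G$ preserves the complex orientation of $V$, and it acts on the tangent spaces of the $T$-orbits through its action on $\mathfrak t$. So $W$ acts on the orientation of $M$ by $\omega$. Poincaré duality now gives
$$H_c^{D-k-2j}(M)^W\cong(\operatorname{Sym}^j\mathfrak t\otimes\omega)^W\ne0.$$
Since $D-k-2j-1>D-2m$, the map $H_c^{D-k-2j}(M)\to H_c^{D-k-2j}(V/T)$ is injective. Taking $W$-invariants shows that $H_c^{D-k-2j}(V/G)\neq0$. ∎

*Proof of Lemma 2.3.1.* Take $V$ from Lemma A.2. The space $V/G$ is the open cone on the finite CW complex $S(V)/G$. Hence
$$H^{i+1}_c(V/G)\cong\widetilde H^i(S(V)/G),$$
naturally with respect to inclusions of representations. In particular, there is a non-zero class $z\in\widetilde H_*(S(V)/G)$.

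Let $V'$ be a $G$-representation with $(V')^T=0$. Taking $G/T$-invariants in Lemma A.1(2) shows that
$$\widetilde H^*(S(V\oplus V')/G)\to\widetilde H^*(S(V)/G)$$
is surjective. The dual map on homology is therefore injective, and the image of $z$ is non-zero. ∎
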